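\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}{Condition}
\renewcommand{\thecondition}{A\arabic{condition}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
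\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A quantitative zero-one law and local limit theorems]
{A quantitative zero-one law for stationary measures and local limit theorems for random matrix products under a second moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local limit theorems for strongly irreducible random walks on $GL(d,\R)$ which are unbounded modulo scalars and have a finite second moment. Proximality is not assumed. For the norms nothing else is needed. For the coefficients we identify an aperiodicity condition, automatic in the proximal case, which is necessary and sufficient for the uniform local limit theorem. With no moment or proximality assumption, we also compute the mass that an ergodic stationary measure gives to an algebraic set, and we bound the mass of sublevel sets of polynomials.
\end{abstract}

\maketitle

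\section{Introduction}

\subsection{Motivation and objectives}
Fix $d\ge 2$ and equip $V=\R^d$ and its dual $V^*$ with their Euclidean norms $|\cdot|$. We write $\langle f,v\rangle=f(v)$, we let $\|\cdot\|$ be the operator norm on $\End(V)$, and we let $\PP(V)$ be the projective space of $V$. For $g\in GL(V)$ put
\[
N(g)=\max\{\|g\|,\|g^{-1}\|\},\qquad \ell(g)=1+\log N(g).
\]
We set $\R_+=(0,\infty)$ and $\log 0=-\infty$. The letters $c,C$ stand for positive constants which may change from line to line.

Let $g_1,g_2,\ldots$ be independent random elements of $GL(V)$ with common law $\mu$, and let $G_n=g_n\cdots g_1$. The closed semigroup generated by $\supp\mu$ is denoted by $\Gamma_\mu$. It is called proximal if one of its elements has a simple dominant eigenvalue. A probability measure $\nu$ on $\PP(V)$ is stationary if $\mu*\nu=\nu$, and ergodic if it is extremal among stationary measures.

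When $\Gamma_\mu$ is strongly irreducible, stationary measures vanish on hyperplanes, by a theorem of Furstenberg \cite{Fur73}. When $\Gamma_\mu$ is also proximal, Grama, Quint and Xiao \cite{GQX20} showed that every algebraic set has mass $0$ or $1$. Under the exponential moment condition $\E N(g_1)^\alpha<\infty$ for some $\alpha>0$, they deduced that
\begin{equation}\label{eq-old}
\PP\big(\log|\langle f,G_nv\rangle|-n\lambda\in[a_1,a_2]\big)\sim\frac{a_2-a_1}{\sigma\sqrt{2\pi n}},
\end{equation}
where $\lambda$ is the Lyapunov exponent and $\sigma^2$ the asymptotic variance. The analogue for $\log|G_nv|$ goes back to Le Page \cite{LeP82}.

Dinh, Kaufmann and Wu \cite{DKW21} made \eqref{eq-old} uniform in the position of the interval, under the same hypotheses. For the group $SL(2,\mathbb C)$ they lowered the moment condition to order two for the norm cocycle and to order three for the coefficients \cite{DKW23}. Recently Grama, Quint and Xiao \cite{GQX26} removed proximality from the local limit theorem for $\log\|G_n\|$, keeping the exponential moment. The central limit theorem is known in greater generality: Benoist and Quint \cite{BQ16a} proved it with a second moment and without proximality.

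Our main objective is to prove the local limit theorem under the hypotheses of \cite{BQ16a}, in every dimension. We do this for the operator norm, for the norm cocycle and for the coefficients. In particular, \eqref{eq-old} holds with a second moment in place of the exponential one. Without proximality the coefficients meet an obstruction of periodic type, and we show that it is the only one.

Our other objective is to strengthen the zero-one law. We describe what it becomes without proximality, and we prove a quantitative form of it, a question left open in \cite{GQX20}.

\subsection{Idea of the proof of the local limit theorem}
We use neither perturbed transfer operators nor characteristic functions. The starting point is an algebraic fact. For any $a\in\R$ there is a product $b$ of elements of $\supp\mu$ whose factors can be rearranged into a product $b'$ with
\[
b'\approx e^ab,
\]
to any prescribed relative accuracy. Forcing the walk to perform a word close to $b$, or to $b'$, at a random time changes its law by a density $1+O(n^{-1/2})$ in $L^2$. Exchanging $b$ for $b'$ usually multiplies $G_n$ by about $e^a$. So the law of $G_n$ is almost invariant under dilations at the precision $n^{-1/2}$, and this turns the central limit theorem into a local one.

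The exchange fails when there is cancellation in the product. Cancellation is also what makes a coefficient much smaller than the norm. We bound its contribution to the probability of a unit window by a small multiple of the concentration function of $\log\|G_n\|$. This gives an inequality which forces the concentration function to be $O(n^{-1/2})$. The bound on cancellations comes from a non-concentration estimate near linear subspaces, which also yields the quantitative zero-one law.

Several ingredients have precedents. The rearrangement lemma is related to the non-arithmeticity theorems of Benoist \cite{Ben00} and of Guivarc'h and Raugi \cite{GR07}. Obtaining a local limit theorem from a central one and a smoothness bound given by local modifications is the approach of R\"ollin and Ross \cite{RR15}. Resampling and a recursive concentration inequality appear in the work of Cai, Shao, Xiao and Zhang \cite{CSXZ26} on Berry--Esseen bounds. Our non-concentration estimate combines the energy method of Gorodetski, Kleptsyn and Monakov \cite{GKM22,Mon24}, a theorem of Varj\'u \cite{Var13}, and Furstenberg's induction on the dimension.

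\section{Main results}

We use the following conditions.

\begin{condition}[Strong irreducibility]\label{A1}
$\Gamma_\mu$ preserves no nonempty finite set of nonzero proper subspaces of $V$.
\end{condition}

\begin{condition}[Unboundedness]\label{A2}
The image of $\Gamma_\mu$ in $PGL(V)$ is not relatively compact.
\end{condition}

\begin{condition}[Second moment]\label{A3}
$\E\,\ell(g_1)^2<\infty$.
\end{condition}

\begin{condition}[Aperiodicity]\label{A4}
There is no nonempty finite set $\mathcal W$ of nonzero proper subspaces of $V$ such that $g\mathcal W=g'\mathcal W$ for all $n\ge1$ and all $g,g'\in(\supp\mu)^n$.
\end{condition}

Proximality implies \ref{A2}. Under \ref{A1}, condition \ref{A4} holds if $\Gamma_\mu$ is proximal, if $d$ is odd, or if $\supp\mu$ contains the identity (Lemma \ref{lem-A4}).

A subset of $\PP(V)$ is algebraic if it is the common zero set of some homogeneous polynomials. The zero-one law of \cite{GQX20} reads as follows.

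\begin{theorem}[Grama, Quint and Xiao]\label{th-GQX}
Assume \ref{A1} and that $\Gamma_\mu$ is proximal. Then the unique stationary measure gives mass $0$ or $1$ to each algebraic subset of $\PP(V)$.
\end{theorem}

The Zariski closure of $\Gamma_\mu$ in $GL(V)$ is a Lie group with finitely many components. Let $L^\circ$ be its identity component for the usual topology, and let $L$ be the group $\Gamma_\mu L^\circ$. For a homogeneous polynomial $P$ of degree $D$ and $x=\R v$, put $|P|(x)=|P(v)|/|v|^D$. Our first result extends Theorem \ref{th-GQX}. Its first assertion is essentially due to Benoist and Quint \cite{BQ14}.

\begin{theorem}\label{th-zero-one}
Assume \ref{A1} and let $\nu$ be an ergodic stationary measure. Then $\nu$ is carried by a compact $L$-orbit whose connected components $\cO_1,\ldots,\cO_k$ have mass $1/k$ each. For every $D\ge1$ there are $c,C>0$ such that, for every $i$, every homogeneous polynomial $P$ of degree $D$ with $\max_{\cO_i}|P|=1$, and all $n\ge1$ and $t>0$,
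\begin{equation}\label{eq-sublevel}
\nu\big(\{x\in\cO_i:|P|(x)\le e^{-t}\}\big)\le Ce^{-cn}+\PP\big(\ell(g_1)+\cdots+\ell(g_n)>ct\big).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor-zero-one}
In the setting of Theorem \ref{th-zero-one}, every algebraic set $Y$ satisfies
\[
\nu(Y)=\frac1k\,\mathrm{card}\{i:\cO_i\subset Y\}.
\]
This is $0$ or $1$ if $\Gamma_\mu$ is proximal, in which case $k=1$, or if the Zariski closure of $\Gamma_\mu$ is Zariski connected. If $\mu$ has an exponential moment, the left side of \eqref{eq-sublevel} is at most $Ce^{-ct}$.
\end{corollary}

For hyperplanes in the proximal case, H\"older regularity is due to Guivarc'h \cite{Gui90}, and sharp bounds under polynomial moments to P\'eneau \cite{Pen24}. In that case one could also reach polynomials by applying these results in a tensor power. Non-concentration of random walks on subvarieties is studied in \cite{Aou13,BB25}, and near subvarieties, for integer matrices, in \cite{HS19}.

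Values other than $0$ and $1$ do occur.

\begin{example}
Let $S$ be the space of traceless symmetric $3\times3$ matrices and $V=S\otimes S\otimes\R^2$. Let $\mu$ have full support in the group generated by $SO(3)\times SO(3)\times SL(2,\R)$ and the exchange of the two copies of $S$. Then \ref{A1} and \ref{A2} hold. Take $s,s'\in S$ with $s$ nonzero and singular and $s'$ invertible. The orbit of $\R(s\otimes s'\otimes e_1)$ is compact and has two components. Let $\nu$ be an ergodic stationary measure on it. The tensors all of whose contractions along the last two factors are singular matrices define an algebraic set $Y$. It contains exactly one of the components, so $\nu(Y)=1/2$.
\end{example}

We turn to limit theorems. Let $\phi(y)=(2\pi)^{-1/2}e^{-y^2/2}$. We rely on \cite[Theorem 1.1]{BQ16a}.

\begin{theorem}[Benoist and Quint]\label{th-CLT}
Assume \ref{A1}, \ref{A2} and \ref{A3}. There are $\lambda\in\R$ and $\sigma>0$ such that $(\log\|G_n\|-n\lambda)/(\sigma\sqrt n)$ converges in law to the standard Gaussian.
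\end{theorem}

We say that variables $X_n$ with values in $[-\infty,\infty)$ satisfy the local limit theorem if, for all real $a_1<a_2$,
\begin{equation}\label{eq-LLT}
\lim_{n\to\infty}\ \sup_{u\in\R}\Big|\sigma\sqrt n\,\PP\big(X_n-n\lambda-u\in[a_1,a_2]\big)-(a_2-a_1)\,\phi\Big(\frac u{\sigma\sqrt n}\Big)\Big|=0 .
\end{equation}
The following is our main result.

\begin{theorem}\label{th-LLT}
Assume \ref{A1}, \ref{A2} and \ref{A3}.
\begin{enumerate}
\item The limit \eqref{eq-LLT} holds for $X_n=\log p(G_n)$, where $p$ is any norm on $\End(V)$. It holds for $X_n=\log|G_nv|$, uniformly in $|v|=1$.
\item The limit \eqref{eq-LLT} holds for $X_n=\log|\langle f,G_nv\rangle|$, uniformly in $|f|=|v|=1$, if and only if \ref{A4} is satisfied.
\end{enumerate}
In particular, \eqref{eq-old} holds uniformly in $|f|=|v|=1$ whenever $\Gamma_\mu$ is strongly irreducible and proximal and $\mu$ has a finite second moment.
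\end{theorem}

No moment of order less than two would suffice, as one sees by multiplying the $g_i$ by independent scalars $e^{\xi_i}$ with $\xi_i$ of infinite variance. Without \ref{A4}, the conclusion can fail even for a fixed coefficient.

\begin{example}
Let $V=\mathbb C\otimes_\R\R^2$ and $g_j=e^{i\alpha}\otimes h_j$, where $\alpha/\pi$ is irrational and the law of $h_j$ has a finite support generating a Zariski dense subsemigroup of $SL(2,\R)$. Then \ref{A1}, \ref{A2} and \ref{A3} hold. One coefficient of $G_n$ equals $\cos(n\alpha)(h_n\cdots h_1)_{11}$. For suitable Liouville numbers $\alpha/\pi$ we have $|\cos(n\alpha)|\le e^{-n}$ infinitely often. Along these $n$ the probability in \eqref{eq-old} is $o(n^{-1/2})$, by Theorem \ref{th-LLT} applied to the $h_j$.
\end{example}

Part (1) of Theorem \ref{th-LLT} contains \cite[Theorem 1.1]{GQX26}, and part (2) contains the local limit theorems of \cite{GQX20,DKW21}. To our knowledge, both parts are new under a second moment in general dimension, even for proximal walks. Local limit theorems in other directions appear in \cite{Haf26}, for inhomogeneous products, and in \cite{BM26}, for walks with a simple top exponent. Our method gives no rate of convergence, and we do not treat the eigenmeasures of transfer operators which are also considered in \cite{GQX20}.

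\section{Auxiliary statements}

Condition \ref{A1} is assumed from now on. We use the following published results.

\begin{itemize}
\item[(R1)] The stabilizer in $PGL(n,\R)$ of a probability measure on $\PP(\R^n)$ is Zariski closed \cite[Theorem 3.2.4]{Zim84}.
\item[(R2)] A real algebraic group acting irreducibly on $V$ is stable under transposition for some scalar product on $V$ \cite{Mos55}.
\item[(R3)] Let $K$ be a compact connected semisimple Lie group. For a probability measure $\vartheta$ on $K$ put $\mathrm{gap}_r(\vartheta)=1-\max\|\varrho(\vartheta)\|$, where $\varrho$ ranges over the nontrivial irreducible unitary representations with highest weight of length at most $r$. There are $c,r_0>0$, depending only on $K$, such that $\mathrm{gap}_r(\vartheta)\ge c\,\mathrm{gap}_{r_0}(\vartheta)(\log r)^{-2}$ for $r\ge\max\{r_0,3\}$ \cite[Theorem 6]{Var13}.
\item[(R4)] For a Zariski dense probability measure on a connected semisimple linear Lie group, every ergodic stationary measure on the projective space is carried by a compact orbit \cite{BQ14}.
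\end{itemize}

\subsection{The structure of the group $L$}
A \emph{word} of length $n\ge1$ is an element of $(\supp\mu)^n$. Let $\Gamma^\circ$ be the semigroup of words lying in $L^\circ$. Since $L/L^\circ$ is finite, finitely many translates of $\Gamma^\circ$ cover all words. Hence $\Gamma^\circ$ is Zariski dense in $L^\circ$, and under \ref{A2} it is unbounded modulo scalars.

By \ref{A1}, $L^\circ$ acts irreducibly on $V$. Its Lie algebra is therefore the sum of its center $\mathfrak z$ and a semisimple ideal $\mathfrak h$. The group $H=[L^\circ,L^\circ]$ is the closed connected subgroup with Lie algebra $\mathfrak h$, and $L^\circ=\exp(\mathfrak z)H$. Write $H=H_cH_{nc}$, where $H_c$ and $H_{nc}$ are the products of the compact and of the noncompact simple factors. These groups are normal in $L$. The commutators of elements of $\Gamma^\circ$ generate a Zariski dense subgroup of $H$. Permuting the factors in a product of elements of $L^\circ$ does not change its class in $L/H$.

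By Schur's lemma, the algebra $\K$ generated by $1$ and $\mathfrak z$ is isomorphic to $\R$ or $\mathbb C$. In the second case $\R_+\exp(\mathfrak z)=\K^*$. In both cases there is a compact set $T\subset\R_+L$ with
\begin{equation}\label{eq-T}
L\subset T\,\R_+H .
\end{equation}

Let $\cA$ be the linear span of $H$ in $\End(V)$. It is an algebra normalized by $L$. For a seminorm $p$ on $\End(V)$ and $g\in L$ define
\[
\kappa_p(g)=\max\{p(x):x\in g\cA,\ \|x\|\le1\}.
\]
This depends only on $gH$, and $p(g)\le\kappa_p(g)\|g\|$. Since $g\cA$ meets $T$, for any $A\in\End(V)$ we have
\begin{equation}\label{eq-kappa}
c\|A\|\le\kappa_p(g)\le\|A\|\qquad\text{if }p(x)=\|Ax\|\text{ or }p(x)=\|xA\|.
\end{equation}

\begin{lemma}\label{lem-simple}
There is $c>0$ such that, for every seminorm $p$ and all $b_1,b_2,b_3\in L$,
\[
\max\{p(xb_2y):x\in b_1\cA,\ y\in b_3\cA,\ \|x\|,\|y\|\le1\}\ge c\|b_2\|\,\kappa_p(b_1b_2b_3).
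\]
\end{lemma}

\begin{proof}
If $V_0$ is an irreducible $H$-submodule of $V$, then $V$ is the sum of the modules $zV_0$, $z\in\K^*$. So $V$ is isotypic and $\cA$ is a simple algebra. Thus for $a\in\cA\setminus\{0\}$ the products $x'ay'$, with $x',y'$ in the unit ball of $\cA$, span $\cA$. By compactness, their convex hull contains the ball of radius $c\|a\|$ in $\cA$.

Write $b_i=t_ia_i$ with $t_i\in T$ and $a_i\in\R_+H$. For $x=t_1t_2x't_2^{-1}\in b_1\cA$ and $y=y't_3\in b_3\cA$ we have $xb_2y=t_1t_2(x'a_2y')t_3$. Since $t_1t_2\cA t_3=b_1b_2b_3\cA$ and $T$ is compact, the lemma follows from the convexity of $p$.
\end{proof}

\subsection{Rearranging a product}

\begin{proposition}\label{prop-rearr}
Assume \ref{A2}. Let $a\in\R$ and $\eta>0$. There are $q\ge1$ and a random pair $(b,b')$ in $L^\circ\times L^\circ$ such that the laws of $b$ and $b'$ have bounded densities with respect to $\mu^{*q}$ and, almost surely,
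\[
bH=b'H,\qquad\|b'-e^ab\|\le\eta\|b'\| .
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ be the closure of $\R_+\Gamma^\circ$ in $\End(V)$. Let $\mathcal R$ be the closure of the set of positive multiples of the pairs $(\gamma_1\cdots\gamma_k,\gamma_{\tau(1)}\cdots\gamma_{\tau(k)})$, where $k\ge1$, $\gamma_i\in\Gamma^\circ$ and $\tau$ is a permutation. Both are semigroups. The set $\mathcal R$ is symmetric, and it contains the analogous pairs with factors in $\Sigma$.

\emph{Step 1: a group of similarities.} Let $r$ be the least rank of a nonzero element of $\Sigma$. By \ref{A2}, $r<d$. Take $x\in\Sigma$ of rank $r$ and, by irreducibility, $\gamma\in\Gamma^\circ$ with $x\gamma x\ne0$. Then $x\gamma$ and its square have rank $r$, so the image $E$ of $x\gamma$ is complementary to its kernel. Let $\pi$ be the projection onto $E$ along this kernel, and let $\mathcal C$ be the set of nonzero $z\in\Sigma$ with $z=\pi z\pi$.

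By minimality of $r$, $\mathcal C$ is a nonempty closed subsemigroup of $GL(E)$, and its elements of norm one form a compact set. Hence $\{z\in\mathcal C:|\det_Ez|=1\}$ is a compact subsemigroup of $GL(E)$, and so a group. Thus $\mathcal C$ is the product of $\R_+$ and a compact group. In particular $\pi\in\Sigma$. Put
\[
B=\{z\in\mathcal C:(\pi,z)\in\mathcal R\}.
\]
This is a closed subgroup of $\mathcal C$; for inverses, use $(z,\pi)(z^{-1},z^{-1})=(\pi,z^{-1})$. We will show that $\pi\in\Lie(B)$.

\emph{Step 2: elements of $\Lie(B)$.} Write $\pi=\lim\lambda_k\gamma_k$ with $\lambda_k>0$ and $\gamma_k\in\Gamma^\circ$. Since $L^\circ$ is connected and irreducible, Zariski density gives $\gamma\in\Gamma^\circ$ with $\pi\gamma\pi\neq0$ and $\gamma E\ne E$. For each $k$, one of $\gamma_kE$ and $\gamma_k\gamma E$ differs from $E$. Along a subsequence, we therefore get elements $y_k=y_k\pi$ of $\Sigma$ with $y_kE\ne E$ which converge to $\pi$ or to $\pi\gamma\pi$. Set $x_k=y_k(\pi y_k)^{-1}\in\Sigma$, the inverse being taken in $\mathcal C$. Then
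\[
x_k=\pi+v_k,\qquad v_k=(1-\pi)v_k\pi\ne0,\qquad v_k\to0 .
\]
We may assume that $v_k/\|v_k\|$ converges to some $v\ne0$.

If $g\in\End(V)$ and $\pi g\pi$ is invertible on $E$, put $\varphi_g=(\pi g\pi)^{-1}\pi g$, a projection onto $E$. If moreover $g\in\Gamma^\circ$, then $\varphi_g\in\Sigma$, and
\[
(\varphi_g\pi x_k,\ \varphi_gx_k\pi)=(\pi,\ \pi+\varphi_gv_k)\in\mathcal R .
\]
So $\pi+\varphi_gv_k\in B$ for large $k$. Taking the power $\lfloor t/\|v_k\|\rfloor$ and passing to the limit gives $\exp(t\varphi_gv)\in B$ for all $t\in\R$. Hence
\begin{equation}\label{eq-Lie}
{\det}_E(\pi g\pi)^2\,\varphi_gv\in\Lie(B).
\end{equation}
The left side extends to a homogeneous polynomial map of $g\in\End(V)$ which vanishes when $\pi g\pi$ is singular on $E$. So \eqref{eq-Lie} holds on $\Gamma^\circ$, and therefore on the Zariski closure $\Sigma'$ of $\R L^\circ$ in $\End(V)$.

\emph{Step 3: a symmetric element.} By (R2) we may use, in this step, a scalar product for which $\Sigma'$ is stable under transposition. Since $\Sigma\subset\Sigma'$, we can apply \eqref{eq-Lie} to $\pi^{\mathsf T}$ and to $x_k^{\mathsf T}$. The map $\pi\pi^{\mathsf T}\pi$ is invertible on $E$, and $\varphi:=\varphi_{\pi^{\mathsf T}}$ is the orthogonal projection onto $E$. For large $k$, $\varphi_k:=\varphi_{x_k^{\mathsf T}}$ is the projection onto $E$ along $(x_kE)^\perp$. We obtain $(\varphi_k-\varphi)v\in\Lie(B)$.

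The space $x_kE$ is the graph of $w_k=(1-\varphi)v_k(1_E+\varphi v_k)^{-1}:E\to E^\perp$, so $\varphi_k-\varphi=w_k^{\mathsf T}(1-\varphi)$. Moreover $w_k/\|v_k\|\to w:=(1-\varphi)v$, and $w\neq0$ because $v$ takes values in $\ker\pi$. Therefore $w^{\mathsf T}w\in\Lie(B)$. This is a nonzero symmetric endomorphism of $E$ whose one-parameter group is bounded modulo scalars. So it is a nonzero scalar, and $\pi\in\Lie(B)$.

\emph{Step 4: conclusion.} Now $(\pi,e^a\pi)\in\mathcal R$. Hence there are words $\gamma_1,\ldots,\gamma_k\in\Gamma^\circ$, of lengths $n_1,\ldots,n_k$, whose product $b$ and some permuted product $b'$ satisfy $\|b'-e^ab\|<\eta\|b'\|$. Replace the $\gamma_i$ by independent matrices, the $i$-th having law $\mu^{*n_i}$ conditioned on a small neighborhood of $\gamma_i$ in $L^\circ$. The resulting pair has the required properties with $q=\sum n_i$.
\end{proof}

\subsection{The aperiodicity condition}

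\begin{lemma}\label{lem-A4}
Condition \ref{A4} holds if $\Gamma_\mu$ is proximal, if $d$ is odd, or if $1\in\supp\mu$.
\end{lemma}

\begin{proof}
Suppose that $\mathcal W$ violates \ref{A4}. If $1\in\supp\mu$, then $\mathcal W$ is $\Gamma_\mu$-invariant, contrary to \ref{A1}. In general $\gamma\gamma'\mathcal W=\gamma'\gamma\mathcal W$ for all words $\gamma,\gamma'$. So $H$ preserves $\mathcal W$ and, being connected, each member of $\mathcal W$. As $L^\circ\subset\K^*H$ is irreducible, this forces $\K\simeq\mathbb C$. Then $d$ is even and $L^\circ$ contains no proximal element. Neither does $\Gamma_\mu$, since each of its elements has a power in $L^\circ$.
\end{proof}

\begin{lemma}\label{lem-tight}
Assume \ref{A4}. Then
\[
\lim_{\rho\to0}\ \limsup_{n\to\infty}\ \sup_{|f|=|v|=1}\PP\big(|\langle f,G_nv\rangle|\le\rho\|G_n\|\big)=0 .
\]
\end{lemma}

\begin{proof}
Fix $1\le j<d$ and let $\alpha_k=\sup\PP(G_kW'=W)$, over subspaces $W,W'$ of dimension $j$. This sequence is nonincreasing. We first show that its limit $\alpha$ is zero.

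Suppose $\alpha>0$. Given $k$, choose $W'$ such that the law of $G_{k^2}W'$ has an atom of mass at least $\alpha/2$. Put $h_m(W)=\PP(G_mW'=W)$, an element of $\ell^2$ of the Grassmannian. Then $\max h_m\ge\alpha/2$ for $m\le k^2$. If $G_n'$ is an independent copy of $G_n$, computing the probability that two independent walks agree at time $m+n$ gives
\[
\E\|G_nh_m-G_n'h_m\|_2^2=2\big(\|h_m\|_2^2-\|h_{m+n}\|_2^2\big).
\]
By the pigeonhole principle, there is $m\le k^2$ for which this is at most $2/k$ for all $n\le k$. The measure $\omega_k=\sum_Wh_m(W)^2\delta_W$ has mass at most $1$, has an atom of mass at least $\alpha^2/4$, and satisfies $\E\|G_n\omega_k-G'_n\omega_k\|_{TV}\le2\sqrt{2/k}$ for $n\le k$. A weak limit point $\omega$ of $(\omega_k)$ has an atom, and $g\omega=g'\omega$ for all words $g,g'$ of equal length. Its atoms of maximal mass contradict \ref{A4}.

Next let $\beta_{j,k}=\sup\PP(G_kv\in W)$, over $v\ne0$ and $\dim W=j$. It is nonincreasing in $k$, and $\beta_{0,k}=0$. With $b_1,b_2,G_k$ independent of law $\mu^{*k}$, the Cauchy--Schwarz inequality gives
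\[
\PP(G_{2k}v\in W)^2\le\PP(G_kv\in b_1^{-1}W\cap b_2^{-1}W)\le\alpha_k+\beta_{j-1,k}.
\]
By induction on $j$, $\beta_{d-1,k}\to0$. Given $\ee>0$, compactness of the unit spheres now provides $k$ and $\rho>0$ with $\PP(|\langle f,G_kv\rangle|\le\rho\|G_k\|)<\ee$ for all unit $f,v$.

For $n>2k$ write $G_n=BG'B'$, where $B$ and $B'$ have $k$ factors each. Conditioning on $G'$, and then on $G'B'$, we see that with probability at least $1-2\ee$,
\[
|\langle f,G_nv\rangle|>\rho\|B\|\,|G'B'v|>\rho^2\|B\|\|G'\|\|B'\|\ge\rho^2\|G_n\|.\qedhere
\]
\end{proof}

\section{Non-concentration estimates}\label{sec-nc}

No moment is assumed in this section. Let $U$ be either a tensor power $V^{\otimes D}$, or $\End(V)$ with the action by left multiplication. Constants may depend on $U$. For $1\le j<\dim U$ there is an $L$-invariant decomposition
\[
\textstyle\bigwedge^jU=U_0^j\oplus U_1^j\oplus U_2^j .
\]
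Here $U_0^j$ is the space of $H$-fixed vectors, $U_1^j$ is the sum of the nontrivial irreducible $H_{nc}$-submodules, and $U_2^j$ is the sum of the nontrivial irreducible $H$-submodules on which $H_{nc}$ acts trivially. Zero summands are ignored below. The image $K_j$ of $H$ in $GL(U_2^j)$ is compact, connected and semisimple. On each projective space we use the distance $\mathbf d$ obtained by identifying a line with its orthogonal projector, in the Euclidean space of symmetric matrices.

\subsection{Decomposition of the law of the walk}
A \emph{shuffle} is the uniform probability measure $\theta$ on a finite family of elements of $L$, repetitions allowed, lying in one coset of $H$. Put $\ell(\theta)=\max\{\ell(s):s\in\supp\theta\}$, and let $\check\theta*\theta$ be the law of $s^{-1}s'\in H$ for independent $s,s'$ of law $\theta$. For $\gamma=(\gamma_1,\ldots,\gamma_k)\in(L^\circ)^k$, let $\theta_\gamma$ be the shuffle given by the $k!$ permuted products of the $\gamma_i$.

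\begin{lemma}\label{lem-mixture}
There are $k,q\ge1$ and a compact set $\Xi\subset(L^\circ)^k$ such that every $\theta\in\Theta:=\{\theta_\gamma:\gamma\in\Xi\}$ has the following properties, for every $j$.
\begin{itemize}
\item[(P1)] There is no probability measure $\omega$ on $\PP(U_1^j)$ such that $s\omega$ is the same for all $s\in\supp\theta$.
\item[(P2)] The image of $\check\theta*\theta$ in $K_j$ satisfies $\mathrm{gap}_{r_0}>0$.
\end{itemize}
Moreover $\mu^{*q}=\E\boldsymbol\theta$, where $\boldsymbol\theta$ is a random shuffle which belongs to $\Theta$ with positive probability and is otherwise a Dirac mass.
\end{lemma}

\begin{proof}
Suppose that a probability measure on $\PP(U_1^j)$ is invariant under all commutators of elements of $\Gamma^\circ$. By (R1) it is $H$-invariant. Each orbit of a unipotent one-parameter group in projective space converges to a fixed point, so by Poincar\'e recurrence the measure is carried by the fixed points of every such subgroup of $H_{nc}$. These subgroups generate $H_{nc}$, which fixes no line in $U_1^j$. This is a contradiction. By compactness, finitely many commutators already have no common invariant probability measure.

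The commutators also generate a dense subgroup of $K_j$, because compact linear groups are Zariski closed. So finitely many of them have no common nonzero fixed vector in the finitely many representations defining $\mathrm{gap}_{r_0}$.

Let $\gamma_1,\ldots,\gamma_k\in\Gamma^\circ$ include all the words involved, and let $n_i$ be their lengths. Every commutator $\gamma_i^{-1}\gamma_{i'}^{-1}\gamma_i\gamma_{i'}$ has the form $s^{-1}s'$ with $s,s'\in\supp\theta_\gamma$. Hence $\theta_\gamma$ satisfies (P1) and (P2). Both properties are open in $\gamma$, so they hold on a product $\Xi$ of compact neighborhoods of the $\gamma_i$.

Let $\gamma'$ have law $\bigotimes_i\mu^{*n_i}$ conditioned on $\Xi$, and let $q=\sum n_i$. Each permuted product of the $\gamma'_i$ has law at most $C\mu^{*q}$. Thus $\mu^{*q}-C^{-1}\E\theta_{\gamma'}$ is a nonnegative measure, which we write as a mixture of Dirac masses.
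\end{proof}

An \emph{$(m,\delta)$-product} is a random matrix $g=h_n\cdots h_1$, $n\ge1$, with independent factors whose laws $\theta_1,\ldots,\theta_n$ are shuffles, such that at least $m$ of the $\theta_i$ belong to $\Theta$ and
\[
0<\delta\le\exp\Big(-\sum_{i=1}^n\ell(\theta_i)\Big).
\]
For such a product the coset $gH$ is not random, $N(g)\le\delta^{-1}$, and $\delta\le e^{-\max\{m,1\}}$. In particular, multiplicative constants can be absorbed into powers of $\delta$.

\subsection{Non-concentration near points}

\begin{lemma}\label{lem-points}
There are $c,C>0$ such that, for every $(m,\delta)$-product $g$ and every $j$,
\[
\PP\big(\mathbf d(gx,y)\le\delta^C\big)\le
\begin{cases}Ce^{-cm}&\text{for }x,y\in\PP(U^j_1),\\ Ce^{-cm^{1/3}}&\text{for }x,y\in\PP(U^j_2).\end{cases}
\]
\end{lemma}

\begin{proof}
\emph{The space $U_1^j$.} We follow the strategy of \cite{GKM22}, with a Gaussian kernel. For a probability measure $\omega$ on $\PP(U_1^j)$ put
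\[
k_r(x,y)=e^{-\mathbf d(x,y)^2/r^2},\qquad\mathcal E_r(\omega)=\iint k_r\,d\omega\,d\omega\le1.
\]
On the ambient Euclidean space, let $\varphi_r(z)$ be the multiple of $e^{-2|z|^2/r^2}$ of $L^2$ norm one. As a function of $z$, the product $\varphi_r(z-x)\varphi_r(z-y)$ is $k_r(x,y)$ times a Gaussian probability density with center $(x+y)/2$ and variance $O(r^2)$. In particular $\mathcal E_r(\omega)=\|\varphi_r*\omega\|_2^2$.

If $s^{-1}$ is $\Lambda$-Lipschitz, then $k_r(sx,sy)\le k_{\Lambda r}(x,y)$. By convexity, every shuffle $\theta$ satisfies
\begin{equation}\label{eq-energy1}
\mathcal E_r(\theta*\omega)\le\mathcal E_{r\exp(C\ell(\theta))}(\omega).
\end{equation}
Fix a constant $\Lambda$ valid for all atoms of all $\theta\in\Theta$. We claim that there are $c,r_1>0$ such that, for all $\omega$,
\begin{equation}\label{eq-energy2}
\mathcal E_r(\theta*\omega)\le(1-c)\,\mathcal E_{\Lambda r}(\omega)\qquad(\theta\in\Theta,\ r\le r_1).
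\end{equation}

Otherwise there are $r_n\to0$, $\theta_n\in\Theta$ and $\omega_n$ with $\mathcal E_{r_n}(\theta_n*\omega_n)/e_n\to1$, where $e_n=\mathcal E_{\Lambda r_n}(\omega_n)$. We may assume that the atoms $s_{n,i}$ of $\theta_n$, $1\le i\le k!$, converge to the atoms $s_i$ of some $\theta\in\Theta$. The functions $f_{n,i}=e_n^{-1/2}\varphi_{r_n}*(s_{n,i}\omega_n)$ have $L^2$ norm at most $1$, and the norm of their average over $i$ tends to $1$. Hence
\begin{equation}\label{eq-energy3}
\|f_{n,i}\|_2\to1,\qquad\|f_{n,i}-f_{n,i'}\|_2\to0 .
\end{equation}
Some ball of radius $r_n$ has $\omega_n$-mass at least $cr_n^C$, so $e_n$ is bounded below by a power of $r_n$. Along a subsequence, the probability measures $e_n^{-1}k_{\Lambda r_n}\,\omega_n\otimes\omega_n$ therefore converge to a measure on the diagonal, which we identify with a probability measure $\omega$ on $\PP(U_1^j)$. They dominate the measures $e_n^{-1}k_{r_n}(s_{n,i}x,s_{n,i}y)\,\omega_n(dx)\omega_n(dy)$, whose masses $\|f_{n,i}\|_2^2$ tend to $1$. So the latter have the same limit. By the product formula for $\varphi_r$, the measures $f_{n,i}^2\,dz$ then converge weakly to $s_i\omega$. Now \eqref{eq-energy3} gives $s_i\omega=s_{i'}\omega$ for all $i,i'$, contrary to (P1). This proves \eqref{eq-energy2}.

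Let $\omega$ be the law of $gx$ and $r=\delta^C$ with $C$ large. When we iterate \eqref{eq-energy1} and \eqref{eq-energy2}, all radii stay below $r_1$, and we get $\mathcal E_r(\omega)\le(1-c)^m$. The first bound follows, since a ball of radius $r$ has $\omega$-mass at most $e^2\mathcal E_r(\omega)^{1/2}$.

\emph{The space $U_2^j$.} By \eqref{eq-T}, $L$ acts on $U_2^j$ by similarities for a suitable scalar product. Using it changes $\mathbf d$ by a bounded factor. For $R\ge2$, the group $L$ then acts orthogonally on the homogeneous polynomials of degree $2R$, viewed as functions on $\PP(U_2^j)$ through unit vectors, with the $L^2$ norm. On this space $\|\cdot\|_\infty\le CR^C\|\cdot\|_2$. Write $\varphi(z)=\langle z,y\rangle^{2R}$ as $\varphi_0+\varphi_1$, where $\varphi_0$ is the average of $\varphi$ under $K_j$.

The group $K_j$ fixes no nonzero vector. So for each $z$ there is a unit $X\in\Lie(K_j)$ such that $t\mapsto\exp(tX)z$, $|t|\le c$, is a bi-Lipschitz curve, with uniform constants. Since $\varphi\le e^{-cR\,\mathbf d(\cdot,y)^2}$, the integral of $\varphi$ along any $K_j$-translate of this curve is at most $CR^{-1/2}$. Averaging over $K_j$ gives $\varphi_0\le CR^{-1/2}$.

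The orthogonal complement of the $K_j$-invariant polynomials contains $\varphi_1$ and is $L$-invariant. Its highest weights under $K_j$ have length $O(R)$. On it, averaging by a shuffle has norm at most $1$. For $\theta\in\Theta$ the square of this norm is the norm of $\check\theta*\theta$, which is at most $1-c(\log R)^{-2}$ by (P2), (R3) and the compactness of $\Xi$. Therefore
\[
\PP\big(\mathbf d(gx,y)\le cR^{-1/2}\big)\le2\,\E\varphi(gx)\le CR^{-1/2}+CR^Ce^{-cm/(\log R)^2}.
\]
Take $\log R$ close to a small multiple of $m^{1/3}$ and recall that $\delta\le e^{-m}$.
\end{proof}

\subsection{Non-concentration near subspaces}
Let $(H',\beta)$ be either $(H_{nc},1)$ or $(H,1/3)$. Let $\mathcal B\subset\End(U)$ be the linear span of the image of $H'$, an algebra normalized by $L$. For $y\in U$ and a subspace $W\subset U$ put
\[
\cD(y,W)=\max\{\dist(ay,W):a\in\mathcal B,\ \|a\|\le1\}.
\]

\begin{proposition}\label{prop-subspaces}
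There are $c,C>0$ such that, for every $(m,\delta)$-product $g$, every unit vector $x\in U$ and every subspace $W\subset U$,
\[
\PP\big(\dist(gx,W)\le\delta^C,\ \cD(gx,W)\ge\delta\big)\le Ce^{-cm^\beta}.
\]
\end{proposition}

\begin{proof}
We argue by induction on $j=\dim W$, and write $C_j\ge2$ for the exponent of $\delta$. Fix $A$ such that all partial products of $g$, and their inverses, have norm at most $\delta^{-A}$ on $U$ and on its exterior powers. The event is empty if $j=0$ and $C_0>A$, or if $j=\dim U$. Let $0<j<\dim U$. We may assume $m\ge2$. The exponents $A_1,A_2,A_3$ below do not depend on $C_j$.

Let $w=w_0+w_1+w_2\in\bigwedge^jU$ be a unit vector representing $W$. Let $w_*=w_1$ if $H'=H_{nc}$ and $\beta=1$; in the other case let $w_*$ be the longer of $w_1,w_2$. For $X\in\Lie(H')$, the map $W\to U/W$ induced by $X$ has norm at most $|Xw|\le C\|X\||w_*|$. The algebra $\mathcal B$ is spanned by $1$ and finitely many products of such $X$, so
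\[
\cD(y,W)\le\dist(y,W)+C|w_*||y|\qquad(y\in U).
\]
Hence the event is empty unless $|w_*|\ge\delta^{A_1}$, which we now assume.

Write $g=g''g'$, where $g'$ and $g''$ are independent $(\lfloor m/2\rfloor,\delta)$-products. Let $b_1,b_2$ be copies of $g''$, with $b_1,b_2,g'$ independent, and put $W_i=b_i^{-1}W$. The lower bound on $|w_*|$ gives
\[
\mathbf d(\R b_1b_2^{-1}w_*,\R w_*)\le\delta^{-A_2}\,\mathbf d(\R b_2^{-1}w,\R b_1^{-1}w).
\]
Apply Lemma \ref{lem-points} to $b_1$, given $b_2$. Outside an event of probability $Ce^{-cm^\beta}$, some unit vector of $W_1$ is at distance at least $\delta^{A_3}$ from $W_2$. There is then a unit linear form $\xi$ which vanishes on $W_2$ and has norm at least $\delta^{A_3}$ on $W_1$. The space $W'=W_1\cap\ker\xi$ has dimension $j-1$ and depends only on $b_1,b_2$.

By the Cauchy--Schwarz inequality, the square of the probability to be bounded is at most the probability that the event holds for both $b_1g'$ and $b_2g'$. In that case $y=g'x$ is within $\delta^{C_j-A}$ of both $W_1$ and $W_2$. Consequently, when $W'$ is defined,
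\[
\dist(y,W')\le3\delta^{C_j-A-A_3},\qquad\cD(y,W')\ge\cD(y,W_1)\ge\delta^{3A}\cD(b_1y,W)\ge\delta^{1+3A}.
\]
Take $C_j=(1+3A)C_{j-1}+A+A_3+2$. Given $b_1$ and $b_2$, the induction hypothesis for $g'$, with $\delta^{1+3A}$ in place of $\delta$, bounds the probability of these two inequalities by $Ce^{-cm^\beta}$.
\end{proof}

\begin{corollary}\label{cor-seminorm}
Let $\Theta$ be associated with $U=\End(V)$. For every $(m,\delta)$-product $g$ and every seminorm $p$ on $\End(V)$,
\[
\PP\big(p(g)<\delta^C\kappa_p(g)\big)\le Ce^{-cm^{1/3}}.
\]
\end{corollary}

\begin{proof}
The space $g\cA=\cA g$ is not random, so we may assume $\kappa_p(g)=1$. By the Hahn--Banach theorem there is a linear form $\xi$ of norm one on $g\cA$ with $|\xi|\le p$. Extend it to $\End(V)$ with the same norm, and let $W=\ker\xi$. With $H'=H$ we have $\dist(g,W)\le Cp(g)$ and $\cD(g,W)\ge c\|g^{-1}\|^{-1}\ge c\delta$. Apply Proposition \ref{prop-subspaces}, with $x$ a multiple of the identity matrix and a fixed power of $\delta$ in place of $\delta$.
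\end{proof}

\section{Proof of Theorem \ref{th-zero-one}}

\emph{Step 1: the support.} The measure $\nu$ is stationary for the law of $G_n$ at its first visit to $L^\circ$ \cite[Lemma 5.7]{BQ16b}, and this law is Zariski dense in $L^\circ$. Send $\R v$ to the line spanned by the average of $zv\otimes zv$ over the elements $z\in\K$ of modulus one. This map is continuous and $L^\circ$-equivariant. Its fibers are the $\K^*$-orbits, and each of them lies in one $L^\circ$-orbit. On the projective span of its image, $L^\circ$ acts through the image of $H$. So by (R4), $\nu$-almost every point has a compact orbit under $L^\circ$, hence under $L$.

By ergodicity, $\nu(LO)\in\{0,1\}$ for every $O$ in a countable base of open sets. Thus almost all points have the same orbit closure, and $\nu$ is carried by one compact orbit $\cO$. Its components are $L^\circ$-orbits, permuted transitively by $\Gamma_\mu$. By stationarity and the maximum principle they have equal masses.

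\emph{Step 2: the compact directions.} We use Section \ref{sec-nc} with $U=V^{\otimes D}$ and $H'=H_{nc}$. The polynomial $P$ defines a linear form on the span of the tensors $v^{\otimes D}$ with $\R v\in\cO_i$. By equivalence of norms, its norm lies between $c$ and $C$. Extend it to a form $\xi$ on $U$ with the same norm, and let $W=\ker\xi$.

For $x=\R v\in\cO$ put $E_x=\mathcal Bv^{\otimes D}$. Since $E_{gx}=gE_x$ for $g\in L$, the map $a\mapsto av^{\otimes D}$ has constant rank as $x$ varies in the compact set $\cO$. Hence $x\mapsto E_x$ is continuous, and
\begin{equation}\label{eq-Ex}
\cD(v^{\otimes D},W)\ge c\,|v|^D\,\|\xi|_{E_x}\| .
\end{equation}
Let $\nu'$ be the image of $\nu$ on the compact $L$-orbit $\cO'=\{E_x:x\in\cO\}$ in a Grassmannian of $U$. The group $\R_+L$ acts on $\cO'$ through $\R_+L/\R_+H_{nc}$, which is compact by \eqref{eq-T}. A stationary measure for a compact group action is invariant under the support of the driving measure, by the maximum principle. By (R1), $\nu'$ is then $L$-invariant, so it is a smooth measure on $\cO'$.

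As $\xi$ varies, the functions $E\mapsto\|\xi|_E\|^2$ stay in a finite-dimensional space of analytic functions on the compact connected manifold $\{E_x:x\in\cO_i\}$. In such a space, the set where $|\psi|<\ee\max|\psi|$ has volume at most $C\ee^c$, uniformly in $\psi$; this follows from \cite[Proposition 3.4]{KM98} and a finite covering. Our function has maximum at least $1$. Thus
\begin{equation}\label{eq-Remez}
\nu\big(\{x\in\cO_i:\|\xi|_{E_x}\|<\delta\}\big)\le C\delta^c\qquad(\delta>0).
\end{equation}

\emph{Step 3: the noncompact directions.} We may assume $m=\lfloor n/q\rfloor\ge1$. Let $\theta_1,\ldots,\theta_m$ be independent copies of $\boldsymbol\theta$ and $\cL=\sum\ell(\theta_j)$. Given these shuffles, let the $h_j$ be independent with laws $\theta_j$, and put $g=h_m\cdots h_1$. If $x=\R v$ is independent of all this and has law $\nu$, with $|v|=1$, then $gx$ has law $\nu$.

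Let $\delta=e^{-t/C_1}$, with $C_1$ large. The $h_j$ are independent of law $\mu^{*q}$ and $\ell(\theta_j)\le C\ell(h_j)$, so
\[
\PP(\cL>t/C_1)\le\PP\big(\ell(g_1)+\cdots+\ell(g_n)>ct\big).
\]
If $t<C_1m$, the left side equals $1$ and we are done. So assume $\delta\le e^{-m}$. Outside the event $\cL>t/C_1$ and an event of probability $Ce^{-cm}$, the matrix $g$ is, given the shuffles, a $(cm,\delta)$-product.

Suppose that this is so, that $gx\in\cO_i$, that $|P|(gx)\le e^{-t}$ and that $\|\xi|_{E_{gx}}\|\ge\delta$. By \eqref{eq-Ex}, the vector $y=(gv)^{\otimes D}$ satisfies
\[
\dist(y,W)\le C\delta^{C_1-D},\qquad\cD(y,W)\ge c\,\delta^{D+1}.
\]
If $C_1$ is large enough, this has probability at most $Ce^{-cm}$, by Proposition \ref{prop-subspaces} with a fixed power of $\delta$. Together with \eqref{eq-Remez} this proves \eqref{eq-sublevel}. \qed

\begin{proof}[Proof of Corollary \ref{cor-zero-one}]
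If $\cO_i\not\subset Y$, some homogeneous polynomial vanishes on $Y$ but not on $\cO_i$. Letting $t\to\infty$ and then $n\to\infty$ in \eqref{eq-sublevel} gives $\nu(Y\cap\cO_i)=0$, which proves the formula.

If $\Gamma_\mu$ is proximal, then $L^\circ$ contains a proximal element. Its attracting point lies in every $\cO_i$, because $\cO_i$ is closed, $L^\circ$-invariant and not contained in a hyperplane. So $k=1$. In the Zariski connected case $L^\circ$ is Zariski dense in $L$, so $Y$ contains all the $\cO_i$ as soon as it contains one. For the last assertion, take $n$ to be a small multiple of $t$ and use the exponential Markov inequality.
\end{proof}

\section{Proof of the local limit theorems}

In this section we assume \ref{A1}, \ref{A2} and \ref{A3}. Put $S_n=\log\|G_n\|$ and
\[
Q_n=\sup_u\PP\big(S_n-u(G_nH)\in[0,1]\big),\qquad M_n=\max_{m\le n}\sqrt m\,Q_m\le\sqrt n,
\]
where $u$ ranges over all Borel functions $L/H\to\R$. Thus
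\begin{equation}\label{eq-window}
\PP\big(|S_m-u(G_mH)|\le t\big)\le(2t+1)M_n/\sqrt m\qquad(m\le n,\ t\ge0).
\end{equation}
For a seminorm $p$, define the \emph{defect} of $g\in L$ by
\[
Z_p(g)=\log\frac{\kappa_p(g)\|g\|}{p(g)}\in[0,\infty]
\]
if $\kappa_p(g)>0$, and by $Z_p(g)=0$ otherwise.

\subsection{Auxiliary results}

\begin{lemma}\label{lem-defect}
There are $C>0$ and a bounded function $e(K)$, tending to $0$ as $K\to\infty$, with the following property. For every seminorm $p$, every Borel function $u$ on $L/H$, and all $n\ge1$, $K\ge1$, $t\ge0$, the variable $Z=Z_p(G_n)$ satisfies
\begin{gather}
\PP(Z\ge n)\le C/n,\qquad\E(Z;\,K\le Z<n)\le e(K),\label{eq-def1}\\
\PP\big(Z\ge K,\ |S_n-u(G_nH)|\le t+Z\big)\le(1+t)\,e(K)\frac{M_n}{\sqrt n}+\frac Cn .\label{eq-def2}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to find a summable sequence $(\ee_j)_{j\ge0}$ such that, whenever $2^j\le n$,
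\begin{gather}
\PP(Z\ge2^j)\le2^{-j}\ee_j,\label{eq-dyad1}\\
\PP\big(Z\ge2^j,\ |S_n-u(G_nH)|\le t+2^{j+1}\big)\le C(1+t)\,\ee_jM_n/\sqrt n .\label{eq-dyad2}
\end{gather}
Indeed, one then splits the range of $Z$ into the intervals $[2^j,2^{j+1})$, and uses \eqref{eq-dyad1} for the largest admissible $j$ to treat the remaining values, including $Z=\infty$. For $j$ below a fixed $j_0$, both bounds hold with constant $\ee_j$, by \eqref{eq-window}.

Let $j\ge j_0$ and $m=2^{j-j_0}$. Take $q$ and $\boldsymbol\theta$ from Lemma \ref{lem-mixture} for $U=\End(V)$, and assume $2^{j_0}\ge4q$. By \ref{A3}, the variable $X=\ell(\boldsymbol\theta)\ge1$ is square integrable. We realize $G_n$ as $BG'B'$, where
\[
B=h_{2m}\cdots h_{m+1},\qquad B'=h_m\cdots h_1 .
\]
Here the $h_i$ are drawn from independent copies $\theta_i$ of $\boldsymbol\theta$, and $G'$ is an independent product of $n-2mq\ge n/2$ steps. Let $\cL=\sum_{i\le2m}\ell(\theta_i)$. Let $\Omega$ be the event that $\cL\le8m\,\E X$ and that each half of the list $(\theta_i)$ has at least $m\,\PP(\boldsymbol\theta\in\Theta)/2$ terms in $\Theta$.

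Condition on the $\theta_i$ and on $G'$, and suppose that $\Omega$ holds. Then $B$ and $B'$ are independent $(cm,\delta)$-products with $\delta=e^{-8m\E X}$. Apply Corollary \ref{cor-seminorm} to $B'$ and the seminorm
\[
p'(y)=\max\{p(xG'y):x\in B\cA,\ \|x\|\le1\}.
\]
Then apply it, given $B'$, to $B$ and the seminorm $x\mapsto p(xG'B')$. Outside an event of probability $Ce^{-cm^{1/3}}$ we obtain, using Lemma \ref{lem-simple},
\[
p(G_n)\ge\delta^Cp'(B')\ge\delta^{2C}\kappa_{p'}(B')\ge c\,\delta^{2C}\|G'\|\kappa_p(G_n)\ge c\,\delta^{2C+1}\|G_n\|\kappa_p(G_n).
\]
This gives $Z\le C'm$, with $C'$ independent of $j_0$. We fix $j_0$ so that also $2^{j_0}>C'$. Then
\[
\PP\big(Z\ge2^j\mid(\theta_i),G'\big)\le\zeta_j:=\mathbf 1_{\Omega^c}+Ce^{-cm^{1/3}} .
\]

Put $\ee_j=\E[(2^j+\cL)\zeta_j]$. Then \eqref{eq-dyad1} is clear. Given the $\theta_i$, the coset $G_nH$ is a function of $G'H$, and $|S_n-\log\|G'\||\le\cL$. So the event in \eqref{eq-dyad2} confines $\log\|G'\|$ to within $t+2^{j+1}+\cL$ of a function of $G'H$. Applying \eqref{eq-window} to $G'$ gives \eqref{eq-dyad2}.

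It remains to check summability. Put $k=2m$. The count of terms in $\Theta$ is too small with probability at most $Ce^{-cm}$. Hence, up to summable terms, $\ee_j$ is at most
\[
C\,\E(\cL;\,\cL>4k\,\E X)\le2C\,\E(\cL-2k\,\E X)_+ .
\]
Let $\cL'$ be the sum of those $\ell(\theta_i)$ which are at most $k$. Then $(\cL-2k\,\E X)_+\le(\cL-\cL')+k^{-3}(\cL'-\E\cL')^4$, so
\[
\E(\cL-2k\,\E X)_+\le k\,\E(X;X>k)+Ck^{-2}\,\E(X^4;X\le k)+Ck^{-1}(\E X^2)^2 .
\]
Since $\E X^2<\infty$, each term is summable as $k$ runs over the powers of two.
\end{proof}

For $R\ge1$, call a Borel function $F:L/H\times(\End(V)\setminus\{0\})\to[-1,1]$ an \emph{$R$-step} if it has the following two properties. First,
\[
|F(z,x)-F(z,x')|\le R\|x-x'\|/\|x\|\qquad\text{for all }z,x,x'.
\]
Second, for some Borel function $u$, each $F(z,\cdot)$ is constant on $\{\log\|x\|>u(z)+R\}$ and constant on $\{\log\|x\|<u(z)-R\}$. We write $F_n^a=F(G_nH,e^aG_n)$.

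\begin{proposition}\label{prop-invariance}
For all $a\in\R$, $R\ge1$ and $\ee>0$ there is $C_\ee=C(a,R,\ee)$ such that, for every $n\ge1$ and every difference $F$ of two $R$-steps,
\[
\sqrt n\,\big|\E F_n^a-\E F_n^0\big|\le\ee M_n+C_\ee\big(\|F_n^a\|_2+\|F_n^0\|_2+n^{-1/2}\big).
\]
\end{proposition}

\begin{proof}
Let $\eta\le1/2$, to be chosen at the end. Take $q$ and $(b,b')$ from Proposition \ref{prop-rearr}, independent of the walk. We may assume $n\ge12q$. Let $I$ be the set of multiples of $q$ in $[n/3,n/2]$.

\emph{Step 1: inserting a word.} If $\varrho$ is the density of the law of $b$, the variables $\varrho(g_{i+q}\cdots g_{i+1})$, $i\in I$, are independent and bounded, with mean $1$. Their average is therefore within $C_\eta n^{-1/2}$ of $1$ in $L^2$. With $A=g_n\cdots g_{i+q+1}$ we have
\[
\E\big[\varrho(g_{i+q}\cdots g_{i+1})F_n^a\big]=\E F(AbG_iH,e^aAbG_i).
\]
The same applies to $b'$ and $F_n^0$. Put $A_0=e^aAb$, $A_1=Ab'$ and $z=AbG_iH=Ab'G_iH$. By the Cauchy--Schwarz inequality, it now suffices to choose $\eta$ so that, for every $R$-step $F$ and every $i\in I$,
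\begin{equation}\label{eq-swap}
\E\big|F(z,A_0G_i)-F(z,A_1G_i)\big|\le\frac{\ee M_n}{2\sqrt n}+\frac Cn .
\end{equation}
In the rest of the proof, $C$ does not depend on $\eta$.

\emph{Step 2: averaging over $G_i$.} Condition on $A,b,b'$ and put
\[
Y=\max\Big\{\log\frac{\|A\|\|b\|}{\|Ab\|},\ \log\frac{\|A\|\|b'\|}{\|Ab'\|}\Big\}.
\]
Then $|\log\|A_0\|-\log\|A_1\||\le Y+1$ and $\|A_0-A_1\|\le\eta e^Y\|A_1\|$. Let $Z$ be the larger of the defects of $G_i$ for the seminorms $\|A_0\,\cdot\,\|$ and $\|A_1\,\cdot\,\|$. By \eqref{eq-kappa}, both $\log\|A_0G_i\|$ and $\log\|A_1G_i\|$ are within $C+Y+Z$ of $\log\|A_1\|+S_i$. So the difference in \eqref{eq-swap} vanishes unless
\begin{equation}\label{eq-near}
|S_i-u'(G_iH)|\le C+Y+Z,\qquad\text{where }u'(gH)=u(AbgH)-\log\|A_1\|.
\end{equation}
Fix $K\ge1$. On $\{Z\ge K\}$ we bound the probability of \eqref{eq-near} by \eqref{eq-def2}, applied to each of the two seminorms. On $\{Z<K\}$ the difference is at most $C\min\{1,\eta e^{Y+K}\}$, and we use \eqref{eq-window}. Since $i\ge n/3$, the conditional expectation of the difference is at most
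\begin{equation}\label{eq-bracket}
C\Big[(1+Y)\,e(K)+(K+Y)\min\{1,\eta e^{Y+K}\}\Big]\frac{M_n}{\sqrt n}+\frac Cn .
\end{equation}

\emph{Step 3: averaging over $A$.} The product $A$ has $n'\ge n/3$ factors. By \eqref{eq-kappa}, $Y$ differs by a bounded amount from the larger of the defects of $A$ for the seminorms $\|\cdot b\|$ and $\|\cdot b'\|$. Let $\Omega$ be the event that both defects are less than $n'$. By \eqref{eq-def1}, applied given $b,b'$, we have $\PP(\Omega^c)\le C/n$, and the variables $Y\mathbf 1_\Omega$ are uniformly integrable as $n$, $i$ and $\eta$ vary. For $K'\ge K$, the expectation on $\Omega$ of the bracket in \eqref{eq-bracket} is at most
\[
Ce(K)+2\,\E(Y\mathbf 1_\Omega;\,Y\ge K')+2K'\eta e^{2K'}.
\]
Choosing $K$, then $K'$, then $\eta$ makes this as small as we wish. This proves \eqref{eq-swap}.
\end{proof}

Put $\chi(s)=\min\{1,\max\{0,s/2\}\}$ and $\psi(s)=\chi(s+1)-\chi(s)$. The function $\psi$ is continuous and nonnegative, is supported in $[-1,2]$, equals $1/2$ on $[0,1]$ and has integral $1$.

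\begin{corollary}\label{cor-concentration}
The sequence $(M_n)$ is bounded. Moreover, for each $\ee>0$ there is $C_\ee$ such that, for all $n\ge1$, all Borel functions $u$ and all Borel sets $E\subset L/H$,
\begin{equation}\label{eq-conc}
\sqrt n\,\PP\big(S_n-u(G_nH)\in[0,1],\ G_nH\in E\big)\le\ee+C_\ee\big(\PP(G_nH\in E)^{1/2}+n^{-1/2}\big).
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop-invariance} with $a=1$ to the $2$-step $\mathbf 1_E(z)\chi(\log\|x\|-u(z))$. This gives \eqref{eq-conc} with $2\ee M_n$ in place of the first term on the right. Taking $E=L/H$ and $\ee=1/4$ yields $\sqrt m\,Q_m\le M_n/2+C$ for all $m\le n$. Hence $M_n\le2C$, and \eqref{eq-conc} follows.
\end{proof}

\subsection{Proof of Theorem \ref{th-LLT}}
We first prove a statement for general seminorms.

\begin{proposition}\label{prop-LLT}
Let $p_n\le\|\cdot\|$ be seminorms on $\End(V)$ such that
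\begin{equation}\label{eq-tight}
\lim_{\rho\to0}\limsup_{n\to\infty}\PP\big(\kappa_{p_n}(G_n)\le\rho\big)=0 .
\end{equation}
Then $X_n=\log p_n(G_n)$ satisfies \eqref{eq-LLT}.
\end{proposition}

\begin{proof}
Let $(u_n)$ be any real sequence, and let $\mathfrak m_n$ be $\sigma\sqrt n$ times the law of $e^{-u_n}G_n$. By Corollary \ref{cor-concentration}, these measures are uniformly bounded on compact subsets of $\End(V)\setminus\{0\}$. We may therefore work along a subsequence for which $\mathfrak m_n$ converges vaguely to some $\mathfrak m$, the seminorms $p_n$ converge to some $p$ uniformly on the unit sphere, and $(u_n-n\lambda)/(\sigma\sqrt n)\to y\in[-\infty,\infty]$. With $\phi(\pm\infty)=0$, it suffices to prove that, for every continuous compactly supported function $\Psi$ on $\R$,
\begin{equation}\label{eq-goal}
\sigma\sqrt n\,\E\Psi(X_n-u_n)\to\phi(y)\int_\R\Psi(s)\,ds ,
\end{equation}
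where $\Psi(-\infty)=0$.

\emph{Step 1: invariance under dilations.} Let $F$ be a Lipschitz function with compact support in $\End(V)\setminus\{0\}$ and $|F|\le1$. The functions $x\mapsto F(e^{-u_n}x)$ are $R$-steps for a fixed $R$. For them, the $L^2$ norms in Proposition \ref{prop-invariance} are $O(n^{-1/4})$. Letting $n\to\infty$ and then $\ee\to0$ gives $\int F(e^ax)\,d\mathfrak m=\int F\,d\mathfrak m$ for every $a$. So in the coordinates $x=e^s\xi$, $\|\xi\|=1$, we have $\mathfrak m=ds\otimes\omega$, where $\omega$ is a finite measure on the unit sphere.

\emph{Step 2: the mass of $\omega$.} Put $d_n(u)=\sigma\sqrt n\,\E\psi(S_n-u)$. Then $d_n(u_n)$ tends to the total mass of $\omega$. Let $\delta>0$ and $J_n=[u_n,u_n+\delta\sigma\sqrt n]$. For $u\in J_n$, apply Proposition \ref{prop-invariance} with $a=1$ to
\[
F(x)=\chi(\log\|x\|-u)-\chi(\log\|x\|-u_n).
\]
By \eqref{eq-window}, the squares of the $L^2$ norms involved are at most $C(\delta+n^{-1/2})$. Hence, for every $\ee>0$,
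\[
\limsup_n\ \sup_{u\in J_n}|d_n(u)-d_n(u_n)|\le\ee+C_\ee\sqrt\delta .
\]
The average of $d_n$ over $J_n$ equals $\delta^{-1}\E\int_{J_n}\psi(S_n-u)\,du$. By Theorem \ref{th-CLT} it tends to $\delta^{-1}\int_0^\delta\phi(y+s)\,ds$. Letting $\delta\to0$ and then $\ee\to0$ shows that $\omega$ has mass $\phi(y)$.

\emph{Step 3: small values of $p_n$.} We claim that, for every $t\ge1$,
\begin{equation}\label{eq-small}
\lim_{\rho\to0}\limsup_n\sqrt n\,\PP\big(p_n(G_n)\le\rho\|G_n\|,\ \min\{|X_n-u_n|,|S_n-u_n|\}\le t\big)=0 .
\end{equation}
Write $\kappa=\kappa_{p_n}(G_n)$ and $Z=Z_{p_n}(G_n)$. When $\kappa>0$ we have $X_n=S_n+\log\kappa-Z$, and $\kappa$ is a function of $G_nH$. So on the event in \eqref{eq-small} we have $|S_n-u(G_nH)|\le t+Z$ for one of the two functions $u=u_n$ and $u=u_n-\mathbf 1_{\{\kappa>0\}}\log\kappa$. Moreover, on this event $Z<K$ implies $\kappa\le\rho e^K$. We use \eqref{eq-def2} on $\{Z\ge K\}$ and \eqref{eq-conc} on $\{Z<K\}$. The upper limit in \eqref{eq-small} is then at most
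\[
C\,t\,e(K)+C(t+K)\Big(\ee+C_\ee\limsup_n\PP(\kappa\le\rho e^K)^{1/2}\Big).
\]
Let $\rho\to0$, using \eqref{eq-tight}, then $\ee\to0$, and then $K\to\infty$. This proves the claim.

\emph{Step 4: conclusion.} Apply \eqref{eq-small} and vague convergence to the open sets $\{e^s\xi:0<s<1,\ p(\xi)<\rho/2\}$. This gives $\omega(\{p=0\})=0$.

Let $\zeta_\rho:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\rho/2]$ and to $1$ on $[\rho,1]$. The functions $\Psi(\log p_n(x))\,\zeta_\rho(p_n(x)/\|x\|)$ are supported in a fixed compact subset of $\End(V)\setminus\{0\}$ and converge uniformly. By Step 1, their integrals against $\mathfrak m_n$ tend to
\[
\int_\R\Psi(s)\,ds\int\zeta_\rho(p(\xi))\,\omega(d\xi).
\]
As $\rho\to0$, the second factor tends to $\phi(y)$ by Step 2, and the error caused by inserting $\zeta_\rho$ tends to $0$ by \eqref{eq-small}. This proves \eqref{eq-goal}.
\end{proof}

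\begin{proof}[Proof of Theorem \ref{th-LLT}]
To obtain uniformity in $f$ and $v$, it suffices to treat arbitrary sequences of unit vectors $f_n$ and $v_n$.

For (1), a norm $p$ can be rescaled so that $c\|\cdot\|\le p\le\|\cdot\|$, which only shifts $u$ by a constant in \eqref{eq-LLT}. Then $\kappa_p\ge c$. For $p_n(x)=|xv_n|$ we have $\kappa_{p_n}\ge c$ by \eqref{eq-kappa}, with $A$ the orthogonal projection onto $\R v_n$. In both cases Proposition \ref{prop-LLT} applies.

For (2), assume \ref{A4} and let $p_n(x)=|\langle f_n,xv_n\rangle|$. Since $\kappa_{p_n}(G_n)\ge p_n(G_n)/\|G_n\|$, Lemma \ref{lem-tight} gives \eqref{eq-tight}, and Proposition \ref{prop-LLT} applies again.

Conversely, let $\mathcal W$ violate \ref{A4}, and let $v$ be a unit vector in some $W\in\mathcal W$. The subspace $G_nW$ takes at most $\mathrm{card}\,\mathcal W$ values. So there are unit forms $f_n$ with
\[
\PP\big(\langle f_n,G_nv\rangle=0\big)\ge1/\mathrm{card}\,\mathcal W .
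\]
If \eqref{eq-LLT} held for $X_n=\log|\langle f_n,G_nv\rangle|$, then integrating over $|u|\le t\sqrt n$ and letting $t\to\infty$ would give $\PP(X_n>-\infty)\to1$. This is a contradiction.

The last assertion of the theorem follows from (2) and Lemma \ref{lem-A4}.
\end{proof}

\end{document}
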